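\documentclass[leqno]{amsproc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\M{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cC{{\mathcal C}}
\def\O{{\mathcal O}}
\def\m{{\mathfrak m}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}

\begin{document}
\title[Small solutions of quadratic NLS in the plane]{Global existence and blow-up near the origin for the two-dimensional quadratic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

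\begin{abstract}
We study small, smooth and localized solutions of the Schr\"odinger equation with nonlinearity $u^2$ in the plane, and with nonlinearity $u^3$ on the line. By removing a logarithmic divergence from the small amplitude expansion, we construct a holomorphic function of the initial datum. When its value lies outside a thin cusp, the solution is global, decays at the linear rate and scatters. Exceptions do occur: there are arbitrarily small Schwartz data whose solutions blow up in finite time. Almost every profile, in a sense made precise below, has arbitrarily small complex multiples which blow up, and we compute the sharp constant in the lifespan.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper deals with the Cauchy problem
\begin{equation}\label{eq:NLS}
 i\d_t u+\frac12\Delta u=\lambda u^k,\quad x\in\R^d,\quad u_{\mid t=0}=u_0,
\end{equation}
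where $\lambda\in\C\setminus\{0\}$ and $(d,k)=(2,2)$ or $(1,3)$. In both cases $k=1+2/d$, so the potential $u^{k-1}$ generated by a free wave has size $1/t$ and just fails to be integrable. The question is whether small, smooth and localized data give global solutions. We show that the answer is no in general, and yes outside a thin set. Our main interest is the plane, but the proofs cover the line at no extra cost. We begin with what is known for higher powers and for other nonlinearities of the same degree.

\subsection{Short range powers}

Let $U(t)=e^{i\frac t2\Delta}$. Above the Strauss exponent, the dispersive estimate for $U(t)$ gives small global solutions regardless of the algebraic form of the nonlinearity \cite{Strauss}. At or below that exponent, the form matters. Global existence for $u^2$ in dimension three is proved in \cite{HN00,GMS3}. In dimension two, Kawamoto, Masaki and Miyazaki \cite{KMM} obtain global existence and scattering for sums of terms $|u|^{\alpha-n}u^n$ with $n\ge1$, for every degree $2<\alpha<3$. The nonlinearity $u^2$ sits at the excluded endpoint $\alpha=2$.

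\subsection{The borderline power}

For the gauge invariant nonlinearity $\lambda|u|^{2/d}u$, with $\lambda\in\R$ and $d\le3$, small solutions are global, and differ from free waves by a logarithmic phase \cite{Ozawa,HN98}. For $|u|^{1+2/d}$, small solutions may blow up \cite{IW}. That proof uses the sign of the nonlinearity, and $u^k$ has no sign.

For \eqref{eq:NLS}, solutions with a prescribed free behavior at infinity are constructed in \cite{MTT,HNST}, for asymptotic states whose Fourier transform vanishes at the origin. Less is known about the initial value problem. In the plane, Cohn \cite{Cohn} used normal forms to extend the existence time for a quadratic equation. Global results for small data, such as \cite{Delort,GMS2,HN12}, require derivatives in the nonlinearity, or a symbol which vanishes at zero frequency. This removes the space-time resonance at the origin, which is present for $u^2$. Almost global existence for quadratic equations in the plane is the subject of the recent preprint \cite{Liu}.

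On the line, Murphy and Pusateri \cite{MP} proved almost global existence for general cubic nonlinearities. Under additional conditions on the data, Hayashi and Naumkin obtained global solutions of cubic equations without gauge invariance, with an extra logarithmic decay in the region $|x|\lesssim\sqrt t$; see \cite{HN15} and the references there.

To our knowledge, it was not known in either dimension whether a small solution of \eqref{eq:NLS} can blow up, and in the plane global existence was not known for any open set of data.

Our starting point is the work of Carles \cite{Carles} on the equation with nonlinearity $|u|^2u$ on the line. There, the first corrector in the small amplitude expansion of the wave operator is a logarithmically divergent time integral. Carles subtracts its explicit resonant part, and uses the Gronwall lemma to connect the resulting expansion with the large time dynamics, at a time which is a negative power of the amplitude. We follow the same two steps. In \cite{Carles} the resonant part only rotates a phase. For \eqref{eq:NLS} it is carried by the zero frequency and it changes the amplitude, so it decides whether the solution stays small.

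\subsection{Main results}

Multiplying $u$ by a constant, we assume from now on that $\lambda=i$. Thus
\begin{equation}\label{eq:Duhamel}
 u(t)=U(t)u_0+\int_0^tU(t-s)\,u(s)^k\,ds.
\end{equation}
We consider positive times, and data in
\[
 \Sigma^3=\{f\in H^3(\R^d);\ |x|^3f\in L^2(\R^d)\}.
\]
We write $T_*(u_0)$ for the maximal existence time. If it is finite, then $\|u(t)\|_{L^\infty}$ is unbounded as $t\to T_*$ (see Section~\ref{sec:notations}). Set
\[
 p=k-1=\frac2d,\qquad c_*=p\,k^{-d/2},\qquad
 \M(f)=\frac1{(2\pi i)^{d/2}}\int_{\R^d}f(x)\,dx,
\]
with $i^{1/2}=e^{i\pi/4}$. So $c_*=1/2$ if $d=2$, and $c_*=2/\sqrt3$ if $d=1$. For $0<\eta<1$, let
\[
 \cC_\eta=\left\{z\in\C;\ \RE z^p>0,\ |\IM z^p|<|z|^{2p-\eta}\right\}.
\]
Near the origin, this set is a cusp around the positive half-axis if $d=2$, and a pair of cusps around the real axis if $d=1$.

\begin{theorem}\label{theo:global}
There is a holomorphic function $\m$, defined near the origin of $\Sigma^3$, with
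\begin{equation}\label{eq:expansion}
\begin{aligned}
 \m(u_0)&=\M(u_0)+\int_0^\infty\left(\M\big((U(t)u_0)^k\big)-\frac{\M(u_0)^k}{k^{d/2}(1+t)}\right)dt\\
 &\quad+\O\big(\|u_0\|_{\Sigma^3}^{2k-1}\big),
\end{aligned}
\end{equation}
and with the following properties. Let $0<\eta<1$, let $\|u_0\|_{\Sigma^3}\le\delta$ with $\delta=\delta(\eta)>0$ small enough, and write $\m=\m(u_0)$.
\begin{itemize}
\item If $\m\notin\cC_\eta$, then $T_*(u_0)=\infty$, and there is $u_+\in L^2$ such that
\[
 \|u(t)\|_{L^\infty}\lesssim(1+t)^{-d/2},\qquad
 \|u(t)-U(t)u_+\|_{L^2}\lesssim(1+t)^{-d/4}.
\]
\item In the same case, for every $R>0$, uniformly for $|x|\le R\sqrt t$,
\[
 u(t,x)=\frac{\omega+o(1)}{(t\log t)^{d/2}}\,e^{i\frac{|x|^2}{2t}}\quad\text{as }t\to\infty,
\]
where $\omega=0$ if $\m=0$, and $\omega^p=-1/c_*$ otherwise.
\item If $\m\in\cC_\eta$, then
\[
 c_*\log\big(1+T_*(u_0)\big)\ge|\m|^{-p}-|\m|^{-\eta}.
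\]
\end{itemize}
\end{theorem}

We call $\m(u_0)$ the \emph{renormalized mean} of $u_0$.

\begin{remark}
Fix any $v_0\in\Sigma^3$. Either $\m(\eps v_0)$ vanishes for all small $\eps\in\C$, or it is equivalent to $c\,\eps^r$ for some $c\ne0$ and some integer $r\ge1$. Hence, on every ray issued from the origin of $\C$ with finitely many exceptions, the solution with datum $\eps v_0$ is global when $|\eps|$ is small. In terms of the original coupling constant, this holds for small $\eps>0$ as soon as $\lambda(\int v_0)^p\notin(-\infty,0]$.
\end{remark}

The second theorem shows that the cusp cannot be removed, and that the lifespan bound is sharp.

\begin{theorem}\label{theo:blowup}
Let $g\in C_c^\infty((1,\infty))$ be nonnegative, with $\int\beta^{-d/2}g(\beta)\,d\beta=1$. Consider the Schwartz function
\[
 v_*(x)=\int_1^\infty e^{i\beta|x|^2/2}g(\beta)\,d\beta,
\]
which satisfies $\M(v_*)=1$.
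\begin{itemize}
\item For every $\eps>0$, the solution with datum $\eps v_*$ blows up in finite time, and
\[
 c_*\log\big(1+T_*(\eps v_*)\big)\le\eps^{-p},\qquad
 \lim_{\eps\to0^+}\eps^p\log T_*(\eps v_*)=\frac1{c_*}.
\]
\item Let $w\in\Sigma^3$ with $\int w=0$. For almost every $\zeta\in\C$,
\[
 \liminf_{\eps\to0,\ \eps\in\C}|\eps|^p\log T_*\big(\eps(v_*+\zeta w)\big)=\frac1{c_*}.
\]
\end{itemize}
\end{theorem}

Every $v_0\in\Sigma^3$ with nonzero integral is a multiple of some $v_*+w$ with $\int w=0$. So the profiles which have arbitrarily small complex multiples leading to blow-up are dense in $\Sigma^3$, and no symmetry is involved. In the plane, for the original coupling constant, the lower limit of $|\eps|\log T_*(\eps v_0)$ is $4\pi/|\lambda\int v_0|$ for the profiles given by the theorem.

Besides the renormalization, the proofs rest on one observation. The functions $e^{i\beta|x|^2/2+i\xi\cdot x}$ with $\beta\ge0$ are stable under products, and the forward free flow maps each of them to another one, times a factor of modulus at most one. Their superpositions thus form a Banach algebra, contained in $L^\infty$, on which the free flow is a contraction. This algebra is not stable under complex conjugation, and we obtain nothing for nonlinearities involving $\overline u$. Nor do we decide the fate of every datum with $\m\in\cC_\eta$.

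Some other ideas are borrowed. The iteration over time scales is modeled on the renormalization group for parabolic equations \cite{BKL}. The favorable role of positive multiples of the phase $|x|^2/2t$ is exploited, by different means, in \cite{KMM}. Proving blow-up through positivity in a transformed variable is in the spirit of \cite{MS}. The passage from one divergent series to almost every member of a complex line goes back to Ilyashenko and P\'erez-Marco in small divisor problems; see \cite{PM}.

\subsection{Outline}

Section~\ref{sec:prelim} introduces the algebra and the estimates which isolate the resonant term. The renormalized mean is constructed in Section~\ref{sec:mean}. In Section~\ref{sec:large}, we match the true solution with the renormalized one, reduce the later evolution to a scalar recursion, and prove Theorem~\ref{theo:global}. Section~\ref{sec:blowup} contains the proof of Theorem~\ref{theo:blowup}.

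\subsection{Notations}\label{sec:notations}

We use the following standard facts. The space $\Sigma^3$ is an algebra embedded in $L^1\cap L^\infty$, with $\|f^k\|_{\Sigma^3}\lesssim\|f\|_{L^\infty}^p\|f\|_{\Sigma^3}$. The group $U(t)$ is strongly continuous on it, and multiplication by $e^{\pm i|x|^2/2}$ is bounded. Picard iteration then gives a unique maximal solution $u\in C([0,T_*);\Sigma^3)$ of \eqref{eq:Duhamel}, which continues as long as it is bounded in $L^\infty$. For each $T$, the set $\{u_0;\ T_*(u_0)>T\}$ is open, and $u_0\mapsto u(T)$ is holomorphic on it.

Let $E(y)=e^{i|y|^2/2}$, and define $V$ by
\begin{equation}\label{eq:selfsim}
 u(t,x)=(1+t)^{-d/2}E(y)V(\tau,y),\qquad \tau=\log(1+t),\quad y=\frac{x}{\sqrt{1+t}}.
\end{equation}
The equation becomes
\begin{equation}\label{eq:V}
 \d_\tau V=\frac i2\Delta V-\frac12y\cdot\nabla V+E^pV^k,\qquad V_{\mid\tau=0}=V_0:=\overline Eu_0.
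\end{equation}
Its linear part generates the semigroup
\[
 (P(\tau)F)(y)=e^{d\tau/2}\,\overline{E(y)}\,\big(U(e^\tau-1)(EF)\big)(e^{\tau/2}y),\qquad\tau\ge0,
\]
which acts on tempered distributions and has norm $e^{d\tau/4}$ on $L^2$.

Constants implied by $\lesssim$ and $\O$ depend only on $d$ in Sections~\ref{sec:prelim} and~\ref{sec:mean}. In Section~\ref{sec:large} they may also depend on $\eta$.

\section{Technical preliminaries}
\label{sec:prelim}

\subsection{An algebra of outgoing waves}

For $\theta=(\beta,\xi)\in\Theta:=[0,\infty)\times\R^d$, set
\[
 e_\theta(y)=e^{i\beta|y|^2/2+i\xi\cdot y},\qquad|\theta|=\beta+|\xi|.
\]
Then $e_\theta e_{\theta'}=e_{\theta+\theta'}$, and for $t\ge0$,
\begin{equation}\label{eq:Uchirp}
 U(t)e_\theta(x)=(1+\beta t)^{-d/2}\exp\left(i\,\frac{\beta|x|^2/2+\xi\cdot x-t|\xi|^2/2}{1+\beta t}\right).
\end{equation}
It follows that $P(\tau)e_\theta=\gamma_\tau(\theta)\,e_{\theta(\tau)}$, where, with $D=1+\beta(1-e^{-\tau})$,
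\begin{equation}\label{eq:flow}
 \theta(\tau)=\left(\frac{e^{-\tau}\beta}{D},\frac{e^{-\tau/2}\xi}{D}\right),\qquad
 \gamma_\tau(\theta)=D^{-d/2}\exp\left(-i\,\frac{(1-e^{-\tau})|\xi|^2}{2D}\right).
\end{equation}
In particular $|\gamma_\tau|\le1$ and $|\theta(\tau)|\le e^{-\tau/2}|\theta|$. We also use $\gamma_\infty$, obtained by setting $e^{-\tau}=0$.

\begin{definition}
We denote by $\A$ the space of functions $F=\int_\Theta e_\theta\,d\nu(\theta)$, where $\nu$ is a complex measure such that $\int(1+|\theta|)\,d|\nu|<\infty$. The norm $\|F\|$ is the infimum of this last integral over all measures which represent $F$.
\end{definition}

A norm without subscript is always that of $\A$.

\begin{lemma}\label{lem:A}
The space $\A$ has the following properties.
\begin{enumerate}
\item It is a Banach algebra with unit, and $\|F\|_{L^\infty}\le\|F\|$. For $f\in H^3$ and $R\ge1$, we have $\|f(\cdot/R)\|\lesssim\|f\|_{H^3}$.
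\item We have $\|P(\tau)F\|\le\|F\|$. The limit
\[
 \ell(F):=\lim_{\tau\to\infty}(P(\tau)F)(0)=\int\gamma_\infty\,d\nu
\]
is a linear form of norm one, with $\ell\circ P(\tau)=\ell$ and $\ell(E^p)=k^{-d/2}$. If $F\in\A\cap L^1$, then $\ell(F)=\M(EF)$.
\item Let $(F_j)$ be bounded in $\A$ and converge pointwise to $F$. Then $F\in\A$, $\|F\|\le\liminf\|F_j\|$ and $\ell(F_j)\to\ell(F)$. Moreover $(P(\tau_j)F_j)(y_j)\to(P(\tau)F)(y)$ whenever $(\tau_j,y_j)\to(\tau,y)$.
\item Let $\mu$ be a complex measure on a closed subset $\Omega$ of a Euclidean space. Let $H$ be continuous on $\Omega\times\R^d$, with $\|H(s,\cdot)\|\le h(s)$ for some continuous, $|\mu|$-integrable $h$. Then the pointwise integral $\int H\,d\mu$ is in $\A$, with norm at most $\int h\,d|\mu|$, and $\ell$ and $P(\tau)$ commute with the integration.
\end{enumerate}
\end{lemma}

\begin{proof}
The weight $1+|\theta|$ is submultiplicative. So $\A$ is the quotient of a convolution Banach algebra of measures by a closed ideal. The last claim in (1) follows from Fourier inversion, since $\int(1+|\xi|)|\widehat f(\xi)|\,d\xi\lesssim\|f\|_{H^3}$ for $d\le2$. Point (2) follows from \eqref{eq:flow} and, for $F\in L^1$, from the expression of $U(t)$ as a convolution.

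For (3), represent $F_j$ by $\nu_j$, with $\int(1+|\theta|)\,d|\nu_j|\le\|F_j\|+1/j$. These measures are bounded and tight. Every subsequence therefore has a further subsequence which converges narrowly, and the limit represents $F$. The weighted total variation is lower semicontinuous for this convergence. The function $\gamma_\infty$ is bounded and continuous, and the functions $\theta\mapsto\gamma_{\tau_j}(\theta)e_{\theta(\tau_j)}(y_j)$ are bounded and converge locally uniformly. This gives (3). Point (4) follows from (3), by using Riemann sums on compact subsets of $\Omega$.
\end{proof}

The semigroup $P(\tau)$ does not make $F$ converge to the constant $\ell(F)$ in $\A$, but it does so in a weaker sense.

\begin{lemma}\label{lem:weak}
For $F,W\in\A$, $\sigma\ge0$ and $y\in\R^d$,
\begin{align}
 |(P(\sigma)F)(y)-\ell(F)|&\lesssim e^{-\sigma/4}(1+|y|)\|F\|,\label{eq:point}\\
 \big|\ell\big((P(\sigma)F-\ell(F))W\big)\big|&\lesssim e^{-\sigma/4}\|F\|\,\|W\|.\label{eq:weak}
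\end{align}
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{eq:holder}
 |\gamma_\infty(\theta+\theta')-\gamma_\infty(\theta')|\lesssim|\theta|^{1/2}(1+|\theta'|).
\end{equation}
This is trivial if $|\theta|\ge1$. If $|\theta|\le1$, the two moduli differ by $\O(|\theta|)$ and the two phases by $\O(|\theta|(1+|\theta'|)^2)$, and we use $|e^{is}-1|\le2|s|^{1/2}$. In the same way, $|e_\theta(y)-1|\lesssim|\theta|^{1/2}(1+|y|)$.

Since $\ell\circ P(\sigma)=\ell$,
\[
 P(\sigma)e_\theta-\ell(e_\theta)=\gamma_\sigma(\theta)\Big(\big(e_{\theta(\sigma)}-1\big)+\big(1-\gamma_\infty(\theta(\sigma))\big)\Big).
\]
Now $|\theta(\sigma)|^{1/2}\le e^{-\sigma/4}(1+|\theta|)$. Evaluate the identity at $y$, or multiply it by $e_{\theta'}$ and apply $\ell$ and \eqref{eq:holder}. Integration against measures representing $F$ and $W$ gives the lemma.
\end{proof}

\subsection{The resonant part of the Duhamel term}

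Let $X$ be the Banach algebra of continuous functions $H$ on $[0,1]\times\R^d$ such that $\|H\|_X=\sup_s\|H(s)\|$ is finite. By Lemma~\ref{lem:A}, $P(\cdot)F\in X$ for $F\in\A$, and
\[
 \D H(\tau)=\int_0^\tau P(\tau-s)\big(E^pH(s)\big)\,ds
\]
defines a bounded operator on $X$. The next lemma says that the time integration upgrades the convergence in Lemma~\ref{lem:weak} to convergence in norm.

\begin{lemma}\label{lem:key}
Let $F_1,\dots,F_k\in\A$, and $\sigma_1,\dots,\sigma_k\ge\sigma\ge0$. Then
\[
 \Big\|\D\Big(\prod_{l=1}^kP(\cdot+\sigma_l)F_l-\prod_{l=1}^k\ell(F_l)\Big)\Big\|_X\lesssim e^{-\sigma/4}\prod_{l=1}^k\|F_l\|.
\]
\end{lemma}

\begin{proof}
Fix $\tau\in[0,1]$. For $\theta_l=(\beta_l,\xi_l)\in\Theta$, set
\begin{equation}\label{eq:I}
 I=\D\Big(\prod_lP(\cdot)e_{\theta_l}\Big)(\tau),\qquad\rho=\sum_l|\theta_l|.
\end{equation}
A subscript $0$ will indicate the value at $\theta_1=\dots=\theta_k=0$. We claim that
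\begin{equation}\label{eq:I-I0}
 \|I-I_0\|\lesssim\rho^{1/2}+\rho.
\end{equation}
By \eqref{eq:flow},
\[
 I=\int_0^\tau C(s)\,e_{(B(s),\Xi(s))}\,ds,\qquad|C|\le1,\quad B+|\Xi|\le p+\rho.
\]
This proves \eqref{eq:I-I0} if $\rho\ge1$.

Let $0<\rho\le1$. The coefficients $C,B,\Xi$ are smooth functions of $s$, $\tau$ and the $\theta_l$, which range over a compact set, and $\Xi_0=0$. Hence
\[
 |C-C_0|+|B-B_0|+|\Xi|+|\Xi'|\lesssim\rho.
\]
Denote by $\phi_\tau(\beta)$ the first component of $\theta(\tau)$. It is the flow of $\dot\beta=-f(\beta)$, with $f(\beta)=\beta+\beta^2$, and $\d_\beta\phi_\tau=e^{-\tau}D^{-2}$. We have $B(s)=\phi_{\tau-s}(\bar\beta(s))$, where $\bar\beta(s)=p+\sum_l\phi_s(\beta_l)$. As $f$ is superadditive,
\[
 B'(s)=\d_\beta\phi_{\tau-s}(\bar\beta)\Big(f(\bar\beta)-\sum_lf(\phi_s(\beta_l))\Big)\ge f(p)\,\d_\beta\phi_{\tau-s}(\bar\beta)\gtrsim1.
\]

Let $\chi\in C_c^\infty(\R^d)$ be equal to one near the origin, and set $\chi_R=\chi(\cdot/R)$ with $R=\rho^{-1/4}$. We can write
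\[
 \chi_R\big(Ce_{(B,\Xi)}-C_0e_{(B_0,0)}\big)=e_{(B_0,0)}\,\psi(\cdot/R),
\]
where
\[
 \psi(y)=\chi(y)\big(Ce^{i(B-B_0)R^2|y|^2/2+iR\Xi\cdot y}-C_0\big).
\]
Since $\|\psi\|_{H^3}\lesssim\rho R^2=\rho^{1/2}$, Lemma~\ref{lem:A} gives $\|\chi_R(I-I_0)\|\lesssim\rho^{1/2}$.

For $y\ne0$, an integration by parts in $s$ gives
\[
 I=\frac{2}{i|y|^2}\left(\Big[\frac C{B'}e_{(B,\Xi)}\Big]_0^\tau-\int_0^\tau\Big(\Big(\frac C{B'}\Big)'+i\frac C{B'}\,\Xi'\cdot y\Big)e_{(B,\Xi)}\,ds\right).
\]
By a dyadic decomposition and the first point of Lemma~\ref{lem:A},
\[
 \big\|(1-\chi_R)|y|^{-2}\big\|\lesssim R^{-2},\qquad\big\|(1-\chi_R)\,y_j|y|^{-2}\big\|\lesssim R^{-1}.
\]
Thus $\|(1-\chi_R)I\|\lesssim R^{-2}+\rho R^{-1}\lesssim\rho^{1/2}$, and the same bound holds for $(1-\chi_R)I_0$. This proves \eqref{eq:I-I0}.

Apply \eqref{eq:I-I0} with $\theta_l$ replaced by $\theta_l(\sigma_l)$. Its right hand side is then bounded by a constant times $e^{-\sigma/4}\prod_l(1+|\theta_l|)$. By \eqref{eq:point} at $y=0$, the same is true of $|\prod_l\gamma_{\sigma_l}(\theta_l)-\prod_l\gamma_\infty(\theta_l)|$. We conclude by integrating against measures representing the $F_l$, using the last point of Lemma~\ref{lem:A}.
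\end{proof}

The last lemma of this section is needed only for scattering in $L^2$.

\begin{lemma}\label{lem:L2}
For $F\in\A$ and $0\le\tau\le1$, we have $\|\D((P(\cdot)F)^k)(\tau)\|_{L^2}\lesssim\|F\|^k$.
\end{lemma}

\begin{proof}
It suffices to prove that $\|I\|_{L^2}\lesssim1+\rho$ in \eqref{eq:I}. We return to the variables $(t,x)$, with $t=e^\tau-1\le e-1$. Up to a constant of modulus one, $Ee_{\theta_l}$ is $e^{i|x-x_l|^2/2r_l}$, where $r_l=1/(1+\beta_l)\le1$ and $|x_l|\le\rho$. Set
\[
 \frac1{r(s)}=\sum_l\frac1{r_l+s},\qquad\bar x(s)=\sum_l\frac{r(s)\,x_l}{r_l+s},\qquad h(s)=\frac{r(s)}{r(s)+t-s}.
\]
Then $|\bar x|\le\rho$, the function $h$ is increasing, and $s/(ke)\le h(s)\le1$. By \eqref{eq:Uchirp}, we must estimate in $L^2_x$ the integral
\[
 \int_0^th(s)^{d/2}\prod_l\Big(\frac{r_l}{r_l+s}\Big)^{d/2}e^{i\Psi(s,x)}\,ds,
\]
where $\Psi(s,x)$ is the critical value of
\[
 x'\mapsto\frac{|x-x'|^2}{2(t-s)}+\sum_l\frac{|x'-x_l|^2}{2(r_l+s)}.
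\]
The critical point is $x'=hx+(1-h)\bar x$. With $\pi_l=(x'-x_l)/(r_l+s)$, it satisfies $(x-x')/(t-s)=\sum_l\pi_l$. Therefore
\[
 \d_s\Psi=\frac12\Big|\sum_l\pi_l\Big|^2-\frac12\sum_l|\pi_l|^2=\sum_{l<l'}\pi_l\cdot\pi_{l'}.
\]
Since $|x'-x_l-hx|\le2\rho$, we get $\d_s\Psi\gtrsim h^2|x|^2$ when $h|x|\ge6\rho$.

For $a=2^{-j}$, $j\ge0$, the set $\{a/2<h\le a\}$ is an interval of length $\O(a)$. On it, the supremum and the total variation of the amplitude are $\O(a^{d/2})$, because the amplitude is a product of two monotone functions. So this interval contributes $\O(a^{1+d/2})$ for every $x$. For $|x|\ge R:=12(1+\rho)a^{-3/2}$, it contributes $\O(a^{d/2-2}|x|^{-2})$, by van der Corput's lemma. Here we use that $\d_s\Psi$ is a rational function of $s$ of bounded degree, so it has a bounded number of intervals of monotonicity. The $L^2$ norm of the contribution is thus at most a constant times
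\[
 a^{1+d/2}R^{d/2}+a^{d/2-2}R^{d/2-2}\lesssim(1+\rho)^{d/2}a^{1-d/4}.
\]
Summing over $j$ ends the proof.
\end{proof}

\section{The renormalized mean}
\label{sec:mean}

Along with \eqref{eq:V}, we consider the equation with a counterterm $z\in\C$,
\begin{equation}\label{eq:Vz}
 \d_\tau V=\frac i2\Delta V-\frac12y\cdot\nabla V+E^p\big(V^k-z^k\big).
\end{equation}
We shall choose $z$ so that $\ell(V)$ converges to $z$ at infinity. The counterterm then cancels the resonant term identified in Lemma~\ref{lem:key}.

\subsection{One time step}

The solution of \eqref{eq:Vz} on $[0,1]$ with datum $F$ is $P(\cdot)F+N$, where
\begin{equation}\label{eq:N}
 N=\D\big((P(\cdot)F+N)^k-z^k\big).
\end{equation}

\begin{lemma}\label{lem:step}
There is $\delta_1>0$ such that, for $\|F\|,|z|<\delta_1$, equation \eqref{eq:N} has a unique small solution $N=N(F,z)\in X$. It is holomorphic in $(F,z)$. If $\|F\|,\|F'\|,|z|\le\varrho<\delta_1$, and $Q=\D((P(\cdot)F)^k-z^k)$, then
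\begin{gather}
 \|N(F,z)\|_X\le2\|Q\|_X,\qquad\|N(F,z)-Q\|_X\lesssim\varrho^p\|Q\|_X,\label{eq:NQ}\\
 \|N(F',0)-N(F,z)\|_X\lesssim\varrho^p\|F'-F\|+|z|^k.\label{eq:Lip}
\end{gather}
If moreover $F\in L^2$, then $N(F,0)\in C([0,1];L^2)$, with norm $\O(\|F\|^k)$.
\end{lemma}

\begin{proof}
Since $X$ is an algebra, the right hand side of \eqref{eq:N} maps the ball $\|N\|_X\le\varrho$ into itself, with Lipschitz constant $\O(\varrho^p)$, provided that $\delta_1$ is small. It is polynomial in $(F,z,N)$, and its value at $N=0$ is $Q$. The contraction principle gives everything but the last claim.

If $z=0$ and $F\in L^2$, the iterates starting from $N=0$ also contract in $C([0,1];L^2)$, because $\A\subset L^\infty$ and $P(\tau)$ is bounded on $L^2$. The first iterate is estimated by Lemma~\ref{lem:L2}.
\end{proof}

We decompose a solution according to the time step at which each piece is created. To a sequence $G_0,G_1,\dots$ in $\A$, we associate
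\begin{equation}\label{eq:seq}
\begin{aligned}
 F_n&=\sum_{j\le n}P(n-j)G_j,&\qquad a_n&=\ell(F_n)=\sum_{j\le n}\ell(G_j),\\
 S_n&=\sum_{j\le n}\|G_j\|,& b_n&=\sum_{j\le n}\kappa^{n-j}\|G_j\|,
\end{aligned}
\end{equation}
where $\kappa=e^{-1/12}$. Note that $|a_n|\le\|F_n\|\le S_n$. Solving \eqref{eq:Vz}, with $V(n)=F_n$, amounts to the recursion
\begin{equation}\label{eq:rec}
 G_0=V_0,\qquad G_{n+1}=N(F_n,z)(1).
\end{equation}

\begin{lemma}\label{lem:seq}
Let $G_0,\dots,G_n\in\A$ with $S_n<\delta_1$, and let $|z|<\delta_1$. For some constant $C_1$ depending only on $d$,
\begin{equation}\label{eq:Nbound}
 \|N(F_n,z)\|_X\le C_1\big(|a_n^k-z^k|+S_n^p\,b_n\big).
\end{equation}
If $G_{n+1}=N(F_n,0)(1)$, and $b_n'=b_n+\|N(F_n,0)\|_X$, then
\begin{equation}\label{eq:astep}
 \big|a_{n+1}-a_n-k^{-d/2}a_n^k\big|\lesssim(|a_n|+b_n')^p\,b_n'.
\end{equation}
\end{lemma}

\begin{proof}
Expanding the $k$-th power and using Lemma~\ref{lem:key}, we get
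\[
 \big\|\D\big((P(\cdot)F_n)^k-a_n^k\big)\big\|_X\lesssim\sum_{j_1,\dots,j_k\le n}\kappa^{\min_l(n-j_l)}\prod_l\|G_{j_l}\|\le k\,S_n^p\,b_n.
\]
Together with \eqref{eq:NQ}, this proves \eqref{eq:Nbound}.

Next, let $N=N(F_n,0)$ and $W(s)=\sum_{j\le n}\big(P(n-j+s)G_j-\ell(G_j)\big)$. Applying $\ell$ to \eqref{eq:N} gives
\[
 a_{n+1}-a_n=\int_0^1\ell\Big(E^p\big(a_n+W(s)+N(s)\big)^k\Big)\,ds.
\]
The term $a_n^k$ contributes $k^{-d/2}a_n^k$. So it is enough to show that
\[
 \big|\ell\big(E^pW^rN^{r'}\big)\big|\lesssim b_n^r\,\|N\|_X^{r'}\quad\text{for }r+r'\le k.
\]
This is clear if $r=0$. Otherwise, expand $W^r$. In each term, apply \eqref{eq:weak} to the factor for which $n-j_l$ is largest, and bound each of the other factors by $2\|G_{j_l}\|$. Since $r\le3$, the gain $e^{-\max_l(n-j_l)/4}$ is at most $\prod_l\kappa^{n-j_l}$, and the claim follows.
\end{proof}

\subsection{Construction of $\m$ and expansion at the origin}

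\begin{proposition}\label{prop:mean}
There is a holomorphic function $\m$, defined for small $V_0\in\A$, such that the recursion \eqref{eq:rec} with $z=\m$ has a solution $(\widetilde G_n)$ defined for all $n\ge0$. The corresponding quantities \eqref{eq:seq} satisfy
\begin{equation}\label{eq:tilde}
 |\m|+\widetilde S_n\lesssim\|V_0\|,\qquad|\widetilde a_n-\m|+\widetilde b_n\lesssim\kappa^{n/2}\|V_0\|.
\end{equation}
If $V_0=\overline Eu_0$ with $u_0$ small in $\Sigma^3$, then \eqref{eq:expansion} holds.
\end{proposition}

\begin{proof}
Let $Y$ be the Banach space of sequences $G=(G_j)_{j\ge1}$ in $\A$ with finite norm $\|G\|_Y=\sup_j\kappa^{-j/2}\|G_j\|$. For $(V_0,G)\in\A\times Y$ small, set $G_0=V_0$ and
\[
 z=\sum_{j\ge0}\ell(G_j),\qquad\Gamma(V_0,G)_{n+1}=N(F_n,z)(1),\quad n\ge0.
\]
With $\varrho=\|V_0\|+\|G\|_Y$, we have
\begin{equation}\label{eq:Ybounds}
 |z|+S_n\lesssim\varrho,\qquad|a_n-z|+b_n\lesssim\kappa^{n/2}\varrho.
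\end{equation}
Hence \eqref{eq:Nbound} gives $\|\Gamma(V_0,G)\|_Y\lesssim\varrho^k$. The weighted components of $\Gamma$ are holomorphic and uniformly bounded on a ball. By the Cauchy estimates, $\Gamma$ is holomorphic with values in $Y$, and its differential is $\O(\varrho^p)$.

The implicit function theorem now provides a holomorphic map $V_0\mapsto\widetilde G$ such that $\widetilde G=\Gamma(V_0,\widetilde G)$ and $\|\widetilde G\|_Y\lesssim\|V_0\|^k$. We let $\m$ be the corresponding value of $z$. Then \eqref{eq:tilde} follows from \eqref{eq:Ybounds}.

The bound on the differential shows that $\widetilde G-\Gamma(V_0,0)$ is $\O(\|V_0\|^{2k-1})$ in $Y$. By \eqref{eq:NQ} and Lemma~\ref{lem:key},
\[
 \Gamma(V_0,0)_{n+1}=\D\big((P(\cdot+n)V_0)^k-\ell(V_0)^k\big)(1)+\O\big(\kappa^n\|V_0\|^{2k-1}\big).
\]
Applying $\ell$ and summing over $n$, we obtain
\[
 \m=\ell(V_0)+\int_0^\infty\ell\Big(E^p\big((P(\tau)V_0)^k-\ell(V_0)^k\big)\Big)\,d\tau+\O\big(\|V_0\|^{2k-1}\big).
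\]
The integral converges absolutely, by \eqref{eq:weak}. If $V_0=\overline Eu_0$, Lemma~\ref{lem:A} gives $\|V_0\|\lesssim\|u_0\|_{\Sigma^3}$, $\ell(V_0)=\M(u_0)$, and
\[
 \ell\big(E^p(P(\tau)V_0)^k\big)=(1+t)\,\M\big((U(t)u_0)^k\big).
\]
The change of variable $\tau=\log(1+t)$ yields \eqref{eq:expansion}.
\end{proof}

\section{Large time behavior of small solutions}
\label{sec:large}

Fix $0<\eta<1$, and let $\|u_0\|_{\Sigma^3}\le\delta$. From now on, $(G_n)$ solves \eqref{eq:rec} with $z=0$, for as long as $S_n<\delta_1$.

This sequence describes the solution $u$. Indeed, suppose that $S_n<\delta_1$, and set
\begin{equation}\label{eq:glue}
 V(j+s)=P(s)F_j+N(F_j,0)(s),\qquad0\le s\le1,\quad0\le j\le n.
\end{equation}
By Lemma~\ref{lem:step}, formula \eqref{eq:selfsim} then defines a bounded solution of \eqref{eq:Duhamel} which is continuous with values in $L^2$. Such solutions are unique, by the Gronwall lemma in $L^2$. So this solution is $u$, and the continuation criterion gives
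\begin{equation}\label{eq:exists}
 \log\big(1+T_*(u_0)\big)>n+1.
\end{equation}

If $\m=0$, then $G_n=\widetilde G_n$ for all $n$. In the next two subsections, we assume that $\m\ne0$.

\subsection{Matching with the renormalized solution}

As in \cite{Carles}, the matching takes place when $t$ is a negative power of the amplitude. The relevant amplitude here is $|\m|$, which may be much smaller than $\|u_0\|_{\Sigma^3}$. Let
\[
 n_0=\big\lceil24k\log(1/|\m|)\big\rceil,\quad\text{so that}\quad\kappa^{n_0/2}\le|\m|^k.
\]

\begin{lemma}\label{lem:match}
If $\delta$ is small enough, then $G_n$ is defined for $n\le n_0$, and
\[
 S_{n_0}\lesssim\delta,\qquad|a_{n_0}-\m|+b_{n_0}\lesssim|\m|^{k-\eta/4}.
\]
\end{lemma}

\begin{proof}
Let $\Delta_n=\sum_{j\le n}\|G_j-\widetilde G_j\|$. This quantity controls the differences between $F_n,a_n,S_n,b_n$ and their counterparts in Proposition~\ref{prop:mean}, and $\Delta_0=0$. As long as $\Delta_n\le\delta$, we have $S_n\lesssim\delta$, and \eqref{eq:Lip} gives
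\[
 \Delta_{n+1}\le(1+C\delta^p)\Delta_n+C|\m|^k.
\]
For $n\le n_0$, we infer
\[
 \Delta_n\le Cn_0|\m|^ke^{C\delta^pn_0}\le C'|\m|^{k-C'\delta^p}\log(1/|\m|).
\]
Since $|\m|\lesssim\delta$, this is at most $|\m|^{k-\eta/4}\le\delta$ when $\delta$ is small. The induction therefore reaches $n_0$, and \eqref{eq:tilde} gives the result.
\end{proof}

\subsection{Reduction to a scalar recursion}

Set $q=k-\eta/2$. Fix $0<\delta_2<\delta_1$ such that $C_1\delta_2^p\le(1-\kappa)/4$. We shall choose a small number $\alpha>0$ depending on $\eta$, and then $\delta$ small depending on $\alpha$ and $\eta$. Let $n_1\le\infty$ be the first index $n\ge n_0$ such that $|a_n|>\alpha$.

\begin{proposition}\label{prop:scalar}
For all integers $n$ with $n_0\le n\le n_1$, the term $G_n$ is defined, and
\begin{equation}\label{eq:cone}
 a_n\ne0,\qquad b_n\le|a_n|^q,\qquad S_n\le\delta_2.
\end{equation}
For $n_0\le n<n_1$, we have $\|N(F_n,0)\|_X\le|a_n|^q$, and $Z_n=a_n^{-p}$ satisfies
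\begin{equation}\label{eq:Z}
 Z_{n+1}=Z_n-c_*+\O\big(|a_n|^{p-\eta/2}\big),\qquad\RE Z_{n+1}\le\RE Z_n-\frac{c_*}2.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:match}, \eqref{eq:cone} holds at $n_0$, and $n_1>n_0$. Assume that \eqref{eq:cone} holds from $n_0$ up to some $n<n_1$. If $C_1\alpha^{\eta/2}\le(1-\kappa)/4$, then \eqref{eq:Nbound} gives
\begin{equation}\label{eq:Gsmall}
 \|G_{n+1}\|\le\|N(F_n,0)\|_X\le\frac{1-\kappa}2|a_n|^q.
\end{equation}
As $q>3/2$, it follows that
\[
 b_{n+1}=\kappa b_n+\|G_{n+1}\|\le\frac{1+\kappa}2|a_n|^q,\qquad|a_{n+1}|\ge(1-\alpha^{1/2})|a_n|.
\]
For small $\alpha$, this propagates the first two conditions in \eqref{eq:cone}.

By \eqref{eq:astep},
\[
 a_{n+1}=a_n\Big(1+k^{-d/2}a_n^p+\O\big(|a_n|^{2p-\eta/2}\big)\Big).
\]
Raising this to the power $-p$ gives the identity in \eqref{eq:Z}. The inequality follows if $\alpha$ is small.

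It remains to bound $S_{n+1}$. The numbers $\RE Z_j$, $n_0\le j\le n$, are at least $c_*/2$ apart, and $|Z_j|\ge\max(|\RE Z_j|,\alpha^{-p})$. Since $q/p>1$,
\[
 \sum_{j=n_0}^n|a_j|^q=\sum_{j=n_0}^n|Z_j|^{-q/p}\lesssim(\alpha^{-p})^{1-q/p}=\alpha^{1-\eta/2}.
\]
With \eqref{eq:Gsmall} and Lemma~\ref{lem:match}, we get $S_{n+1}\lesssim\delta+\alpha^{1-\eta/2}$. Thus $S_{n+1}\le\delta_2$ if $\alpha$ and $\delta$ are small.
\end{proof}

\begin{lemma}\label{lem:exit}
If $\delta$ is small enough and $n_1<\infty$, then $|\m^{-p}-c_*n_1|<|\m|^{-\eta}$. In particular, $\m\in\cC_\eta$.
\end{lemma}

\begin{proof}
For $n_0\le n<n_1$, we have $|Z_{n_1}|<\alpha^{-p}\le|Z_n|$. So \eqref{eq:Z} implies
\[
 \frac{c_*}2(n_1-n)\le\RE(Z_n-Z_{n_1})\le2|Z_n|.
\]
By Lemma~\ref{lem:match}, $Z_{n_0}=\m^{-p}+\O(|\m|^{-\eta/4})$. Hence $n_1-n_0\lesssim|\m|^{-p}$, and
\[
 \sum_{n=n_0}^{n_1-1}|a_n|^{p-\eta/2}\lesssim\sum_{j=1}^{n_1-n_0}j^{-1+\frac\eta{2p}}\lesssim|\m|^{-\eta/2}.
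\]
Summing \eqref{eq:Z}, we find
\[
 |\m^{-p}-c_*n_1|\lesssim\alpha^{-p}+n_0+|\m|^{-\eta/2}.
\]
Since $|\m|\lesssim\delta$, the first claim follows when $\delta$ is small. It gives $|\IM\m^{-p}|<|\m|^{-\eta}$. It also gives $\RE\m^{-p}>0$, because $|\m|^{-p}>|\m|^{-\eta}$. These two inequalities mean that $\m\in\cC_\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:global}}

The function $\m$ and its expansion are given by Proposition~\ref{prop:mean}. If $\m\ne0$, then either $n_1=\infty$ and $u$ is global, or \eqref{eq:exists} and Lemma~\ref{lem:exit} give
\[
 c_*\log(1+T_*)\ge c_*n_1\ge|\m|^{-p}-|\m|^{-\eta}.
\]
This proves the third point.

Suppose now that $\m\notin\cC_\eta$. Then $\m=0$ or $n_1=\infty$. In both cases $S_n\le\delta_2$ for all $n$. So $u$ is global, and $V$ is bounded in $\A$, hence in $L^\infty$. In view of \eqref{eq:selfsim}, this is the decay estimate. Let $t_n=e^n-1$. For $t_n\le t\le t_{n+1}$, \eqref{eq:glue} and the last part of Lemma~\ref{lem:step} give
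\[
 \|U(-t)u(t)-U(-t_n)u(t_n)\|_{L^2}=(1+t)^{-d/4}\|N(F_n,0)(\tau-n)\|_{L^2}\lesssim e^{-dn/4}.
\]
Summing over $n$ produces $u_+$ and the rate of convergence.

For the second point, \eqref{eq:point} and \eqref{eq:glue} show that, for $0\le s\le1$,
\begin{equation}\label{eq:local}
 |V(n+s,y)-a_n|\lesssim(1+|y|)\,b_n+\|N(F_n,0)\|_X.
\end{equation}
If $\m=0$, then $a_n$ and the right hand side decay exponentially in $n$ for bounded $y$, by \eqref{eq:tilde} and \eqref{eq:Nbound}. This gives the claim with $\omega=0$.

If $\m\ne0$, then $\RE Z_n\to-\infty$ by \eqref{eq:Z}. So $a_n\to0$, and then $Z_n/n\to-c_*$. Since $a_{n+1}/a_n\to1$, the sequence $n^{1/p}a_n$ converges to one of the roots of $\omega^p=-1/c_*$. For bounded $y$, the right hand side of \eqref{eq:local} is $\O(|a_n|^q)=o(|a_n|)$. As $1/p=d/2$, the claim follows from \eqref{eq:selfsim}. \qed

\section{Blow-up of small solutions}
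\label{sec:blowup}

\subsection{An invariant cone}

We now work in the original variables. For $t\ge0$, let $\cP_t$ be the set of functions $f\in\Sigma^3$ of the form
\[
 f(x)=\int e^{i\beta|x|^2/2}\,d\nu(\beta),
\]
where $\nu$ is a finite nonnegative measure on $[1/(1+t),\infty)$. The function $v_*$ is a Schwartz function of $|x|^2$, and it belongs to $\cP_0$.

\begin{lemma}\label{lem:cone}
The set $\cP_t$ is a closed convex cone in $\Sigma^3$, stable under products. For $0\le s\le t$, we have $U(t-s)\cP_s\subset\cP_t$. If $f\in\cP_t$, then $\M(f)=\int\beta^{-d/2}\,d\nu\ge0$. If $f_1,\dots,f_k\in\cP_t$, then
\begin{equation}\label{eq:super}
 \M(f_1\cdots f_k)\ge\frac{k^{-d/2}}{1+t}\,\M(f_1)\cdots\M(f_k).
\end{equation}
\end{lemma}

\begin{proof}
If a sequence in $\cP_t$ converges in $\Sigma^3$, it converges uniformly. The Fourier transforms of the associated measures then converge uniformly on a half-line, and on $\R$ by conjugation. L\'evy's continuity theorem shows that $\cP_t$ is closed.

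Products correspond to convolutions of measures. By \eqref{eq:Uchirp}, $U(t-s)$ multiplies $e^{i\beta|x|^2/2}$ by a factor in $(0,1]$, and increases $1/\beta$ by $t-s$. This gives the invariance properties. For the formula for $\M(f)$, let $\sigma\to0^+$ in
\[
 \int f(x)e^{-\sigma|x|^2/2}\,dx=\int\Big(\frac{2\pi}{\sigma-i\beta}\Big)^{d/2}d\nu(\beta).
\]

Finally, if $(1+t)\beta_l\ge1$ for all $l$, then
\[
 \beta_1+\dots+\beta_k\le k(1+t)^p\beta_1\cdots\beta_k.
\]
Raise this to the power $-d/2$, use $pd/2=1$, and integrate against the $k$ measures. This gives \eqref{eq:super}.
\end{proof}

\begin{proof}[Proof of the first point of Theorem~\ref{theo:blowup}]
Let $u_0=\eps v_*$ with $\eps>0$. If $u(t_0)\in\cP_{t_0}$, then every Picard iterate starting from time $t_0$ belongs to $\cP_t$ at time $t$, by Lemma~\ref{lem:cone}. Hence $u(t)\in\cP_t$ for all $t<T_*$.

Since $\M\circ U(t)=\M$, the function $a(t)=\M(u(t))$ satisfies
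\[
 a'(t)=\M\big(u(t)^k\big)\ge\frac{k^{-d/2}}{1+t}\,a(t)^k,\qquad a(0)=\eps.
\]
Therefore $0<a(t)^{-p}\le\eps^{-p}-c_*\log(1+t)$ for all $t<T_*$, which is the upper bound on $T_*$. By \eqref{eq:expansion}, $\m(\eps v_*)=\eps+\O(\eps^k)$, and Theorem~\ref{theo:global} gives the matching lower bound.
\end{proof}

\begin{remark}
The Gaussians $e^{-\beta|x|^2/2}$ obey the same rules, for products and for the heat flow, as the functions $e^{i\beta|x|^2/2}$ do here. On the cone, \eqref{eq:NLS} is thus a copy of the equation $\d_tw=\frac12\Delta w+w^k$ at the Fujita exponent, for which positive solutions blow up \cite{Fujita,Hayakawa}. The proof above does not use this correspondence.
\end{remark}

\subsection{Higher order correctors and general profiles}

As in \cite{CaGa}, we expand the solution with datum $\eps v$ in powers of $\eps$. The coefficients are $u_1(t)=U(t)v$ and
\begin{equation}\label{eq:Taylor}
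 u_n(t)=\sum_{n_1+\dots+n_k=n}\int_0^tU(t-s)\big(u_{n_1}\cdots u_{n_k}\big)(s)\,ds,\qquad n\ge2.
\end{equation}
Set $R(t)=\big(c_*\log(1+t)\big)^{-1/p}$.

\begin{lemma}\label{lem:radius}
If $v=v_*$ and $t>0$, the radius of convergence of $\sum_n\eps^n\M(u_n(t))$ is at most $R(t)$.
\end{lemma}

\begin{proof}
By induction, $u_n(t)\in\cP_t$. We have $\M(u_1)=1$, and for $n\ge2$, \eqref{eq:super} gives
\[
 \frac d{dt}\M(u_n)\ge\frac{k^{-d/2}}{1+t}\sum_{n_1+\dots+n_k=n}\M(u_{n_1})\cdots\M(u_{n_k}),\qquad\M(u_n(0))=0.
\]
The Taylor coefficients of $\eps\big(1-c_*\eps^p\log(1+t)\big)^{-1/p}$ satisfy the same relations with equality. They are nonnegative, so by induction they bound the numbers $\M(u_n(t))$ from below. Their series has radius of convergence $R(t)$.
\end{proof}

\begin{proof}[Proof of the second point of Theorem~\ref{theo:blowup}]
Let $v_\zeta=v_*+\zeta w$, and for $\eps\ne0$ set
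\[
 L(\eps,\zeta)=c_*|\eps|^p\log\big(1+T_*(\eps v_\zeta)\big)\in(0,\infty].
\]
We have $\m(\eps v_\zeta)=\eps+\O(|\eps|^k)$, uniformly for bounded $\zeta$. So Theorem~\ref{theo:global} gives
\begin{equation}\label{eq:lower}
 L(\eps,\zeta)\ge1-o(1)\quad\text{as }\eps\to0,\text{ uniformly for bounded }\zeta.
\end{equation}
The function $L$ is lower semicontinuous, so its infimum over any compact annulus in $\eps$ is a Borel function of $\zeta$.

Suppose that $\liminf_{\eps\to0}L(\eps,\zeta)>1$ on a set of positive measure. Then there are $\Lambda>1$, $\eps_0>0$, a closed disc $\mathbb D$ centered at the origin, and a compact set $K\subset\mathbb D$ of positive measure, such that
\[
 L(\eps,\zeta)>\Lambda^p\quad\text{for }\zeta\in K,\ 0<|\eps|\le\eps_0.
\]
Let $\vartheta=|K|/|\mathbb D|$, and choose $0<\Lambda'<1$ such that $\Lambda'':=\Lambda^\vartheta(\Lambda')^{1-\vartheta}>1$. By the above inequality and \eqref{eq:lower}, we can fix $t$ so large that $T_*(\eps v_\zeta)>t$ on the two compact sets
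\[
 \{|\eps|\le\Lambda R(t),\ \zeta\in K\}\quad\text{and}\quad\{|\eps|\le\Lambda'R(t),\ \zeta\in\mathbb D\}.
\]
The function $(\eps,\zeta)\mapsto\M(u(t))$ is holomorphic near these sets, and bounded on them by some constant $C$. By \eqref{eq:Taylor}, its $n$-th Taylor coefficient in $\eps$ is a polynomial $Q_n(\zeta)$. The Cauchy estimates give
\[
 |Q_n|\le C\big(\Lambda R(t)\big)^{-n}\ \text{ on }K,\qquad|Q_n|\le C\big(\Lambda'R(t)\big)^{-n}\ \text{ on }\mathbb D.
\]
Since $\log|Q_n|$ is subharmonic, its value at the origin is at most its average over $\mathbb D$. Hence
\[
 |Q_n(0)|\le C\big(\Lambda''R(t)\big)^{-n}\quad\text{for all }n.
\]
As $\Lambda''>1$, this contradicts Lemma~\ref{lem:radius}. Therefore $\liminf_{\eps\to0}L(\eps,\zeta)=1$ for almost every $\zeta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKL}
J.~Bricmont, A.~Kupiainen, and G.~Lin.
\newblock Renormalization group and asymptotics of solutions of nonlinear parabolic equations.
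\newblock {\em Comm. Pure Appl. Math.}, 47:893--922, 1994.

\bibitem{Carles}
R.~Carles.
\newblock Dynamics near the origin of the long range scattering for the one-dimensional {S}chr\"odinger equation.
\newblock arXiv preprint, February 2024.

\bibitem{CaGa}
R.~Carles and I.~Gallagher.
\newblock Analyticity of the scattering operator for semilinear dispersive equations.
\newblock {\em Comm. Math. Phys.}, 286:1181--1209, 2009.

\bibitem{Cohn}
S.~Cohn.
\newblock Resonance and long time existence for the quadratic semilinear {S}chr\"odinger equation.
\newblock {\em Comm. Pure Appl. Math.}, 45:973--1001, 1992.

\bibitem{Delort}
J.-M. Delort.
\newblock Global solutions for small nonlinear long range perturbations of two dimensional {S}chr\"odinger equations.
\newblock {\em M\'em. Soc. Math. Fr.}, 91, 2002.

\bibitem{Fujita}
H.~Fujita.
\newblock On the blowing up of solutions of the {C}auchy problem for $u_t=\Delta u+u^{1+\alpha}$.
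\newblock {\em J. Fac. Sci. Univ. Tokyo Sect. I}, 13:109--124, 1966.

\bibitem{GMS3}
P.~Germain, N.~Masmoudi, and J.~Shatah.
\newblock Global solutions for 3{D} quadratic {S}chr\"odinger equations.
\newblock {\em Int. Math. Res. Not.}, 2009(3):414--432, 2009.

\bibitem{GMS2}
P.~Germain, N.~Masmoudi, and J.~Shatah.
\newblock Global solutions for 2{D} quadratic {S}chr\"odinger equations.
\newblock {\em J. Math. Pures Appl.}, 97:505--543, 2012.

\bibitem{Hayakawa}
K.~Hayakawa.
\newblock On nonexistence of global solutions of some semilinear parabolic differential equations.
\newblock {\em Proc. Japan Acad.}, 49:503--505, 1973.

\bibitem{HN98}
N.~Hayashi and P.~I. Naumkin.
\newblock Asymptotics for large time of solutions to the nonlinear {S}chr\"odinger and {H}artree equations.
\newblock {\em Amer. J. Math.}, 120:369--389, 1998.

\bibitem{HN00}
N.~Hayashi and P.~I. Naumkin.
\newblock On the quadratic nonlinear {S}chr\"odinger equation in three space dimensions.
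\newblock {\em Int. Math. Res. Not.}, 2000(3):115--132, 2000.

\bibitem{HN12}
N.~Hayashi and P.~I. Naumkin.
\newblock Global existence for two dimensional quadratic derivative nonlinear {S}chr\"odinger equations.
\newblock {\em Comm. Partial Differential Equations}, 37:732--752, 2012.

\bibitem{HN15}
N.~Hayashi and P.~I. Naumkin.
\newblock Logarithmic time decay for the cubic nonlinear {S}chr\"odinger equations.
\newblock {\em Int. Math. Res. Not.}, 2015(14):5604--5643, 2015.

\bibitem{HNST}
N.~Hayashi, P.~I. Naumkin, A.~Shimomura, and S.~Tonegawa.
\newblock Modified wave operators for nonlinear {S}chr\"odinger equations in one and two dimensions.
\newblock {\em Electron. J. Differential Equations}, No. 62, 2004.

\bibitem{IW}
M.~Ikeda and Y.~Wakasugi.
\newblock Small data blow-up of $L^2$-solution for the nonlinear {S}chr\"odinger equation without gauge invariance.
\newblock {\em Differential Integral Equations}, 26:1275--1285, 2013.

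\bibitem{KMM}
M.~Kawamoto, S.~Masaki, and H.~Miyazaki.
\newblock Global well-posedness and scattering in weighted space for nonlinear {S}chr\"odinger equations below the {S}trauss exponent without gauge-invariance.
\newblock arXiv:2409.08432, 2024.

\bibitem{Liu}
X.~Liu.
\newblock Almost global existence for quadratic {S}chr\"odinger equations in two dimensions.
\newblock arXiv:2610.34237, 2026.

\bibitem{MS}
S.~Montgomery-Smith.
\newblock Finite time blow up for a {N}avier--{S}tokes like equation.
\newblock {\em Proc. Amer. Math. Soc.}, 129:3025--3029, 2001.

\bibitem{MTT}
K.~Moriyama, S.~Tonegawa, and Y.~Tsutsumi.
\newblock Wave operators for the nonlinear {S}chr\"odinger equation with a nonlinearity of low degree in one or two space dimensions.
\newblock {\em Commun. Contemp. Math.}, 5:983--996, 2003.

\bibitem{MP}
J.~Murphy and F.~Pusateri.
\newblock Almost global existence for cubic nonlinear {S}chr\"odinger equations in one space dimension.
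\newblock {\em Discrete Contin. Dyn. Syst.}, 37:2077--2102, 2017.

\bibitem{Ozawa}
T.~Ozawa.
\newblock Long range scattering for nonlinear {S}chr\"odinger equations in one space dimension.
\newblock {\em Comm. Math. Phys.}, 139:479--493, 1991.

\bibitem{PM}
R.~P\'erez-Marco.
\newblock Total convergence or general divergence in small divisors.
\newblock {\em Comm. Math. Phys.}, 223:451--464, 2001.

\bibitem{Strauss}
W.~A. Strauss.
\newblock Nonlinear scattering theory at low energy.
\newblock {\em J. Funct. Anal.}, 41:110--133, 1981.

\end{thebibliography}

\end{document}
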